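\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}^n}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\e}{\mathbf{e}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\title{The ball minimizes the buckling load of a clamped plate in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $n\ge48$ the ball has the least first buckling eigenvalue among all open subsets of $\R$ of given volume. The dimensions $2\le n\le47$ were settled recently by Tang and Zhang and by Dai, Sun and Zhang. Thus the conjecture of P\'olya and Szeg\H{o} holds in every dimension. We also determine the case of equality and prove a stability estimate with the optimal exponent. The proof combines a pointwise identity for the Hessian with a weighted Faber--Krahn inequality.
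\end{abstract}

\centerline{MSC2020: 35P15, 35J40, 49Q10, 49R05.}

\section{Introduction}

Let $\Omega\subset\R$, $n\ge2$, be an open set of finite positive measure. Its buckling eigenvalue and its first Dirichlet eigenvalue are
\[
\Lambda(\Omega):=\inf_{0\ne u\in H^2_0(\Omega)}\frac{\int|\Delta u|^2}{\int|\nabla u|^2},
\qquad
\lambda_1(\Omega):=\inf_{0\ne w\in H^1_0(\Omega)}\frac{\int|\nabla w|^2}{\int w^2}.
\]
On a smooth bounded domain, a minimizer of the first quotient satisfies
\[
\Delta^2u+\Lambda(\Omega)\Delta u=0\ \text{ in }\Omega,\qquad u=\partial_\nu u=0\ \text{ on }\partial\Omega,
\]
and it need not have one sign. Both eigenvalues scale like an inverse squared length. We therefore always assume $|\Omega|=|B|$, where $B$ is the unit ball.

The following conjecture goes back to P\'olya and Szeg\H{o} \cite{PS}.
\begin{center}
\emph{No open set has a smaller buckling eigenvalue than the ball of the same volume.}
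\end{center}
Szeg\H{o} \cite{Sz} verified it when the first eigenfunction is positive. Ashbaugh and Bucur \cite{AB} and Stollenwerk \cite{St} proved existence of optimal sets. Willms and Weinberger (see \cite{AB}) showed that a smooth, simply connected optimal plane domain is a disc. Knappmann and Wagner \cite{KW} extended this conditional result to higher dimensions by means of the second domain variation. Starting from Payne's inequality $\Lambda\ge\lambda_2$, Ashbaugh and Laugesen \cite{AL} obtained the conjectured bound up to a factor which is less than one and tends to one as $n\to\infty$.

In 2026 Tang and Zhang \cite{TZ} announced a proof in the plane. They turn a test function $u$ into a membrane test function, homogeneous in $(u,\nabla u)$, and compare the two energies pointwise after adding two divergence terms. Dai, Sun and Zhang \cite[Theorem 1.1]{DSZ} developed this calibration in higher dimensions and proved, for all open sets of finite positive measure,
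\begin{equation}\label{dsz}
\Lambda(\Omega)\ge\frac{\Lambda(B)}{\lambda_1(B)}\,\lambda_1(\Omega)\qquad\text{if }2\le n\le47.
\end{equation}
By the Faber--Krahn inequality, this gives the conjecture in those dimensions. They also proved that their calibration fails for every $n\ge48$. Suragan \cite{Su} applied a related construction to the vibrating plate.

Here we settle all the remaining dimensions. For $n\ge48$ we find $c_n>0$ such that
\begin{equation}\label{main}
\Lambda(\Omega)-\Lambda(B)\ge c_n\big(\lambda_1(\Omega)-\lambda_1(B)\big).
\end{equation}
Nothing is assumed about the regularity or the topology of $\Omega$, or about the eigenfunction. Together with \eqref{dsz}, this proves the conjecture for all $n$, identifies the minimizers and yields sharp stability (Theorem~\ref{thm}). In particular it contains the theorem of \cite{KW}. The proof of \eqref{main} does not use the results of \cite{TZ,DSZ}, but the homogeneous substitution and the form of the divergence terms are due to these authors.

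The argument runs as follows. In Section 2 we estimate the eigenfunction of the ball. In Section 3 we prove a weighted inequality
\[
\int\alpha(r)|\nabla w|^2-\lambda(r)\,w^2\ge0
\]
in which $r$ may be an \emph{arbitrary} measurable function on $\Omega$. The main condition is that $\alpha$ be monotone. In Section 4 we associate with a function $b$ of one variable, called a multiplier, an identity
\[
|\nabla^2u|^2-\Lambda(B)|\nabla u|^2+\Div X=\alpha(r)|\nabla w|^2-\lambda(r)\,w^2+Q_b .
\]
Here $r$ is determined by $|\nabla u|/|u|$, and $Q_b$ is a quadratic form which vanishes for the eigenfunction of the ball.

The calibration of \cite{TZ,DSZ} is the case $\alpha\equiv1$, which leaves no choice for $b$. The new point is that a variable weight makes $b$ free. We choose it explicitly and show that $\alpha$ is monotone (Section 5) and that $Q_b$ is positive (Section 6). Section 7 concludes the proof.

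\section{The eigenfunction of the ball}

Until Section 7 we assume $n\ge48$, and we write
\[
N:=n-1,\qquad a:=\frac{n+2}2\ge25,\qquad N=2a-3.
\]
Radial functions on $B$ are regarded as functions of $r\in[0,1]$ or of
\[
\sigma:=\frac{1-r^2}2\in[0,\tfrac12],\qquad\text{and we abbreviate}\quad x:=r^2=1-2\sigma .
\]
A prime means $d/d\sigma$, and a subscript $r$ means $d/dr$.

Let $j_1<j_2<\dots$ be the positive zeros of the Bessel function $J_{n/2}$, and let $\Lambda_0:=j_1^2$. By the product formula, a multiple of $r^{-n/2}J_{n/2}(j_1r)$ equals
\[
f=\sigma f_1,\qquad f_1:=\prod_{k\ge2}\Big(1+\frac\sigma{\sigma_k}\Big),\qquad \sigma_k:=\frac12\Big(\frac{j_k^2}{j_1^2}-1\Big)>0 .
\]
It solves $xf''-2af'+\Lambda_0f=0$. Hence $U:=\int_0^\sigma f$ satisfies
\begin{equation}\label{U}
\Lambda_0U=nf-xf'+1,
\end{equation}
that is, $\Delta U+\Lambda_0U=1$. Separation of variables shows that $\Lambda(B)=\Lambda_0$, and that $U$ is the only first eigenfunction up to a factor (see \cite{AL}). We set
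\begin{gather*}
Y:=\frac{f'}f=\frac1\sigma+Y_1,\qquad K:=-Y'=\frac1{\sigma^2}+K_1,\\
Y_1=\sum_{k\ge2}\frac1{\sigma+\sigma_k},\qquad K_1=\sum_{k\ge2}\frac1{(\sigma+\sigma_k)^2},\\
v:=\frac Uf,\qquad D:=v',\qquad \rho:=Yv=1-D,\qquad \delta:=\frac12-D,\qquad m:=\frac v\sigma .
\end{gather*}
The scaled variables $s:=a\sigma$ and $t:=av$ will make our estimates independent of $n$. The equation for $f$ becomes
\begin{equation}\label{ric}
xK=\Lambda_0-2aY+xY^2 ,
\end{equation}
and Taylor expansion at $\sigma=0$ gives
\begin{gather*}
Y_1(0)=a,\qquad K_1(0)=\tfrac13(\Lambda_0-a^2-4a),\\
D(0)=\tfrac12,\qquad D'(0)=-\tfrac13a,\qquad D''(0)=\tfrac14\Lambda_0-a .
\end{gather*}
Since $\Lambda_0$ is the first Dirichlet eigenvalue of the unit ball in $\mathbb{R}^{n+2}$, the test function $(1-r^2)^3$ shows that $\Lambda_0\le\frac65a(a+6)$. As $a\ge25$ and $K_1(0)>0$, we obtain
\begin{equation}\label{Lam}
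a^2+4a<\Lambda_0\le\tfrac43a^2+4a,\qquad K_1(0)\le\tfrac19a^2,\qquad D''(0)\le\tfrac13a^2 .
\end{equation}

The next lemma contains all that we need about these functions. Logarithmic convexity of Laplace integrals, which enters its proof, is also a tool in \cite{DSZ}.

\begin{lemma}\label{ball}
For $0<\sigma\le\frac12$ the following hold.
\begin{itemize}
\item[(a)] $\max\{\frac12,\frac9{9+s}\}\le Y_1/a\le1$, \ $t\le2\rho$, \ $K\ge\sigma^{-2}$ \ and \ $-K'\le2K/\sigma$.
\item[(b)] $0<D\le m\le\frac12$, \ $0\le-vD'\le D\delta$, \ $\delta\le\frac23t$ \ and \ $\frac12D\le Kv^2\le\rho D$.
\item[(c)] $D''\le-aD'$, \ $-D'\ge\frac a3e^{-s}$ \ and \ $D\le\frac16+\frac13e^{-s}$.
\item[(d)] $D\le\frac3{6+4s}$ \ and \ $t\le\bar t(s):=\frac34\log(1+\frac23s)$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof} (a) The function $Y_1$ decreases, and $Y_1(\frac12)=\frac{\Lambda_0}{2a}-2>\frac a2$ by \eqref{ric} and \eqref{Lam}. Hence $t=a\rho/Y\le2\rho$. Jensen's inequality with the weights $1/(a\sigma_k)$ gives $Y_1\ge a/(1+\sigma K_1(0)/a)\ge9a/(9+s)$. The bounds for $K$ hold term by term.

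(b), (c) By \eqref{U},
\[
\Lambda_0v=2a-xY_1-\frac{1-1/f_1}\sigma,\qquad -(xY_1)'=\sum_{k\ge2}\frac{1+2\sigma_k}{(\sigma+\sigma_k)^2}.
\]
The product $1/f_1$ is completely monotone on $[0,\infty)$. So is $(1-1/f_1)/\sigma$, being the mean of $-(1/f_1)'$ over $[0,\sigma]$. Therefore $D$ is completely monotone. By Bernstein's theorem, $D$ and $-D'$ are positive, decreasing and logarithmically convex. In particular $D\le m\le\frac12$.

Since $dD/dv=D'/D$ increases, $D$ is a convex function of $v$. Comparing its slopes with a chord gives $-D'/D\le\delta/v\le\frac23a$. The bounds for $Kv^2$ now follow from
\begin{equation}\label{Dprime}
D'=Kv-YD .
\end{equation}
The quotient $D''/(-D')$ decreases, and it is at most $a$ at $\sigma=0$ by \eqref{Lam}. Two integrations complete the proof of (c).

(d) Equation \eqref{ric} can be written as
\[
xK_1=\Lambda_0-2\,\frac{a-Y_1}\sigma-4Y_1-2aY_1+xY_1^2 .
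\]
We differentiate it and use that $K_1$ and $(a-Y_1)/\sigma$ decrease. This gives
\begin{equation}\label{K1}
Y_1^2\ge K_1(3+a-xY_1)\ge K_1(3+2s).
\end{equation}
By \eqref{Dprime}, $D'=\frac KY(1-D)-YD$. We claim that $\bar D:=3/(6+4s)$ satisfies $\bar D'\ge\frac KY(1-\bar D)-Y\bar D$. With $y:=Y_1/a$, this inequality is equivalent to
\[
(3+4s)\frac{K_1}{a^2}+\frac{6(1-y)}s+\frac{6y-4}{3+2s}\le3y^2 .
\]
Write $y=1/(1+h)$. By (a), $0\le h\le1$ and $s\ge9h$. In view of \eqref{K1}, it suffices to show that
\[
6h(1+h)\le s+\frac s{3+2s}\,(1+2h+4h^2).
\]
The right hand side increases with $s$, and at $s=9h$ it exceeds the left hand side by $6h(1-h)(1+4h)/(1+6h)\ge0$. This proves the claim. Consequently $(\bar D-D)f/Y$ is nondecreasing. It vanishes at $\sigma=0$, so $D\le\bar D$. Integration gives $t\le\bar t$. \hfill$\square$

\section{A weighted Faber--Krahn inequality}

Let $\alpha>0$ and $\beta$ be smooth functions of $r\in[0,1)$ with $\beta(0)=0$ and $\beta_r\ge0$. Define
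\begin{equation}\label{gamma}
\gamma:=\beta_r+\frac Nr\beta,\qquad \lambda:=\gamma-\frac{\beta^2}\alpha .
\end{equation}
We assume that $\alpha$ and $\lambda$ are bounded, and that
\begin{equation}\label{hyp}
\gamma_r=\frac{2\beta\beta_r}\alpha,\qquad \alpha_r\le0 .
\end{equation}
The next lemma follows from the classical rearrangement argument and a dualization.

\begin{lemma}\label{FK}
Let $w\ge0$ be Lipschitz continuous on $\R$, with compact support of measure less than $|B|$. Then for every measurable function $r:\R\to[0,1)$,
\[
\int\alpha(r)|\nabla w|^2-\lambda(r)\,w^2\ge0 .
\]
\end{lemma}

\noindent{\bf Proof} For $h\ge0$ let $R(h)\le R(0)<1$ be the radius of a ball with the same measure as $\{w^2>h\}$. Put $\varrho:=R(w^2)$, and let $w^*$ be the Schwarz rearrangement of $w$. The coarea formula, the isoperimetric inequality and the divergence theorem give
\[
\int\beta(\varrho)|\nabla(w^2)|\ge\int_0^\infty\beta(R(h))\,|\partial B_{R(h)}|\,dh
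=\int_0^\infty\!\!\int_{B_{R(h)}}\gamma\;dh=\int_B\gamma\,(w^*)^2 .
\]
At each point, $R((w^*)^2)$ is at most the distance to the origin, and $\gamma$ is nondecreasing. By equimeasurability, the last integral is thus at least $\int\gamma(\varrho)w^2$. Hence
\begin{equation}\label{iso}
\int2\beta(\varrho)\,w|\nabla w|-\gamma(\varrho)\,w^2\ge0 .
\end{equation}
By \eqref{hyp}, for either order of $r$ and $\varrho$,
\[
\gamma(\varrho)-\gamma(r)=\int_r^\varrho\frac{d(\beta^2)}\alpha\ge\frac{\beta(\varrho)^2-\beta(r)^2}{\alpha(r)} .
\]
Therefore the integrand in \eqref{iso} is at most
\[
\alpha(r)|\nabla w|^2+\Big(\frac{\beta(\varrho)^2}{\alpha(r)}-\gamma(\varrho)\Big)w^2\le\alpha(r)|\nabla w|^2-\lambda(r)\,w^2 .
\]
This is the assertion. \hfill$\square$

\section{Calibrations}

Let $P:=-U_r=rf$ and
\[
\kappa:=-\frac{P_r}P=rY-\frac1r,\qquad z:=\frac PU=\frac rv,\qquad d:=\frac{z_r}z=z-\kappa=\frac{v+xD}{rv}>0 .
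\]
Then $z$ maps $[0,1)$ increasingly onto $[0,\infty)$. From \eqref{ric} we get
\begin{equation}\label{kap}
\kappa_r=\kappa^2-\frac Nr\kappa+\Lambda_0-\frac N{r^2},\qquad
(r^NP^2\kappa_r)_r=Nr^{N-2}P^2\Big(\kappa+\frac2r\Big).
\end{equation}

Let $b$ be a smooth function of $\sigma\in[0,\frac12]$ with $b(0)=0$ and $b'(0)=\frac23$. We define
\begin{equation}\label{defs}
\begin{gathered}
G:=2Yb+b',\qquad W:=2+Nb-xG,\qquad E:=\tfrac12(G+W'),\\
H:=Y-E,\qquad M:=xY+W-1,\qquad \Sigma:=YM-H .
\end{gathered}
\end{equation}
The functions $G,W,E$ are smooth on $[0,\frac12]$, and $W(0)=0$. We call $b$ a \emph{multiplier} if $M>0$ and $\Sigma>0$ on $(0,\frac12]$. For a multiplier we set
\begin{equation}\label{mu}
\mu:=\kappa+\frac2r+\frac{(r^{N-2}P^2b)_r}{r^{N-2}P^2},\qquad
\mu_1:=\kappa_r+\frac{Nb}{r^2},\qquad
\theta:=\kappa+\frac{\mu_1-\mu_r}{2\mu}.
\end{equation}
In the variable $\sigma$ we have $M'=-(xK+G+2H)$ and
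\begin{equation}\label{musig}
\mu=\frac Mr,\qquad \mu_1=\frac Mx+xK+G,\qquad \frac\theta r=Y-\frac HM=\frac\Sigma M .
\end{equation}
Since $\mu-\kappa=W/r$, both $\mu-\kappa$ and $\theta-\kappa$ are smooth near $\sigma=0$ and vanish there. So we may define $\psi$ by $\psi_r=-\theta\psi$ and $\psi/P\to1$ as $r\to1$. Put
\[
\beta:=\frac{\mu P^2}{\psi^2},\qquad \alpha:=\frac\beta\theta,
\]
and let $\gamma,\lambda$ be given by \eqref{gamma}. The functions $\psi,\beta/r,\alpha,\lambda$ are smooth in $\sigma\in(0,\frac12]$. Near $\sigma=0$, the functions $\psi/P$, $\mu/\theta$ and $\alpha$ are smooth and equal to $1+O(\sigma^2)$. With \eqref{kap} it follows that $\lambda=\alpha(\theta_r-\theta^2+N\theta/r)+\alpha_r\theta$ is bounded.

By \eqref{mu}, $\beta_r/\beta=\mu_1/\mu$. By \eqref{kap} and \eqref{mu}, $(r^NP^2\mu_1)_r=Nr^{N-2}P^2\mu$, which says that $(r^N\psi^2\beta_r)_r=Nr^{N-2}\psi^2\beta$. Equivalently,
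\begin{equation}\label{gr}
\gamma_r=2\theta\beta_r=\frac{2\beta\beta_r}\alpha .
\end{equation}
Thus the first condition in \eqref{hyp} holds for every multiplier.

\medskip
Now let $u\in C_c^\infty(\R)$ and $q:=|\nabla u|$. Where $(u,\nabla u)\ne0$, we define $r\in[0,1]$ by $z(r)=q/|u|$, and we evaluate all radial functions at this $r$. Set
\[
w:=q\,\frac\psi P=|u|\,\frac\psi U,\qquad
X:=b\,(\Delta u\,\nabla u-\nabla^2u\,\nabla u)+\frac{W+Nb}v\,u\nabla u .
\]
Where $(u,\nabla u)=0$, we put $r=0$, $w=0$ and $X=0$. The variable $\sigma$ is a smooth function of $q^2/u^2$ where $u\ne0$, and of $|u|/q$ where $q\ne0$. The quotient $(W+Nb)/v$ is smooth on $[0,\frac12]$. Hence $w$, $b\nabla u$ and the last term of $X$ are positively homogeneous functions of $(u,\nabla u)$, of degree one or two, which are Lipschitz continuous on the unit sphere. It follows that $w$ and $X$ are Lipschitz continuous on $\R$, also across the nodal set. They are supported in $\operatorname{supp}u$. Define
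\begin{equation}\label{Q}
Q_b:=|\nabla^2u|^2-\Lambda_0q^2+\Div X-\alpha|\nabla w|^2+\lambda w^2 .
\end{equation}
No third derivatives occur in $\Div X$. Where $u\neq0$, $Q_b$ is a continuous function of $(u,\nabla u,\nabla^2u)$. On $\{u=0\}$ it vanishes almost everywhere.

We compute $Q_b$ at a point where $u\ne0$ and $q\ne0$. Everything is invariant under $u\mapsto-u$, so let $u>0$. In an orthonormal frame with first vector $\e:=-\nabla u/q$, write
\[
-\nabla^2u=q\begin{pmatrix}\xi-\kappa&Z^{\mathsf T}\\ Z&\frac hN\,\mathrm{Id}+T\end{pmatrix},\qquad h=\frac Nr+\eta,\qquad \operatorname{tr}T=0 .
\]
Then
\[
\nabla q=q\big((\xi-\kappa)\e+Z\big),\qquad \nabla r=\Big(1+\frac\xi d\Big)\e+\frac Zd,\qquad \Div\e=h .
\]
Moreover $X=bq^2(h\e-Z)+gq^2\e$ with $g:=\kappa-\mu-Nb/r$, and $\nabla w=w\big((\zeta\xi-\theta)\e+\zeta Z\big)$ with $\zeta:=(z-\theta)/d$. Using $\Div(\Delta u\nabla u-\nabla^2u\nabla u)=(\Delta u)^2-|\nabla^2u|^2$, we find
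\begin{align*}
q^{-2}|\nabla^2u|^2&=(\xi-\kappa)^2+\frac{h^2}N+2|Z|^2+|T|^2,\\
q^{-2}\Div X&=b\Big(2(\xi-\kappa)h+\frac{N-1}Nh^2-2|Z|^2-|T|^2\Big)-\frac{b_r}d|Z|^2\\
&\quad+(b_rh+g_r)\Big(1+\frac\xi d\Big)+g\big(2(\xi-\kappa)+h\big),\\
q^{-2}(\alpha|\nabla w|^2-\lambda w^2)&=\frac\mu\theta\big((\zeta\xi-\theta)^2+\zeta^2|Z|^2\big)+\mu\theta-\mu_1-\frac{N\mu}r .
\end{align*}
By \eqref{mu}, $g_r+Nb_r/r=2\mu(\theta-\kappa)=2\mu d(1-\zeta)$. So the coefficients of $\eta$, of $\xi$ and of $1$ in $q^{-2}Q_b$ are
\begin{gather*}
\frac2r+b_r+2b\Big(\frac{N-1}r-\kappa\Big)+g,\qquad -2\kappa+\frac{2Nb}r+2g+2\mu,\\
\mu_1-\frac{Nb}{r^2}-\kappa^2+\frac Nr\kappa-\Lambda_0+\frac N{r^2}.
\end{gather*}
All three vanish by \eqref{kap} and \eqref{mu}. We have obtained the following identity.

\begin{lemma}\label{id}
Let $b$ be a multiplier. Where $u\ne0$ and $\nabla u\ne0$,
\[
\frac{Q_b}{q^2}=(1-L)\xi^2+2\tilde b\,\xi\eta+\frac{1+(N-1)b}N\,\eta^2+(2-2\tilde b-L)|Z|^2+(1-b)|T|^2,
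\]
with
\[
\tilde b:=b+\frac{b_r}{2d},\qquad L:=\frac{\mu\zeta^2}\theta=\frac{xC^2}\Sigma,\qquad C:=\frac{DM+vH}{v+xD}.
\]
\end{lemma}

All these coefficients are bounded. As $\sigma\to0$ we have $\tilde b=O(\sigma)$, $\zeta=1+O(\sigma^2)$ and $L=1+O(\sigma^2)$. Hence there is a constant $k_b$ such that
\begin{equation}\label{upper}
|Q_b|\le k_b\,\mathcal D,\qquad \mathcal D:=q^2\big(\sigma^2\xi^2+\eta^2+|Z|^2+|T|^2\big).
\end{equation}
Note that $\mathcal D$ does not depend on $b$.

\begin{remark}\label{dir}\upshape
The calibration of \cite{TZ,DSZ} belongs to this family. Let $\psi_0$ be the first Dirichlet eigenfunction of $B$, normalized by $\psi_0/P\to1$ as $r\to1$. Put $\theta_0:=-(\psi_0)_r/\psi_0$ and
\[
b_0:=\frac{r^2}N\Big(\frac{\psi_0^2}{P^2}(\theta_0)_r-\kappa_r\Big).
\]
The Riccati equation $(\theta_0)_r=\theta_0^2-N\theta_0/r+\lambda_1(B)$ gives $(r^N\psi_0^2(\theta_0)_r)_r=Nr^{N-2}\psi_0^2\theta_0$. With \eqref{kap} this yields
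\[
(r^{N-2}P^2b_0)_r=r^{N-2}P^2\Big(\frac{\theta_0\psi_0^2}{P^2}-\kappa-\frac2r\Big).
\]
Both $\theta_0$ and $\kappa$ equal $\frac1{1-r}+\frac N2+O(1-r)$, so the bracket tends to $-2$ as $r\to1$. Also $P^2b_0\to0$. Hence $b_0$ is smooth on $[0,\frac12]$, with $b_0(0)=0$ and $b_0'(0)=\frac23$. From \eqref{mu} we get $\mu=\theta_0\psi_0^2/P^2$ and $\theta=\theta_0$. Thus $b_0$ is a multiplier with $\psi=\psi_0$, $\alpha\equiv1$ and $\lambda\equiv\lambda_1(B)$. We shall use only the bound \eqref{upper} for it.
\end{remark}

\section{Monotonicity of the weight}

From now on
\begin{equation}\label{b}
b:=\frac43v\Big(1+\frac{\tau t}6\Big),\qquad \tau:=1-\frac{25}a\in[0,1).
\end{equation}
Then $b(0)=0$, $b'=\frac43D(1+\frac13\tau t)$ and
\[
G=2+\frac43\delta+\frac49\tau t=2+v\chi,\qquad \chi:=\frac{4\delta}{3v}+\frac49\tau a .
\]
Lemma \ref{ball} and $1/a=(1-\tau)/25$ give
\begin{equation}\label{basic}
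\begin{gathered}
\chi\le\frac23N-\frac{82}9,\qquad 0\le G'\le D\chi,\\
2\le G\le\min\Big\{\frac{32}9,\,2+\frac43t\Big\},\qquad b\le\frac8{75}\Big(1-\frac23\tau\Big).
\end{gathered}
\end{equation}
In particular
\begin{equation}\label{W}
W=4\sigma+Nb-xv\chi\ge\tfrac12Nb,\qquad M=1+Nb+x(Y-G)>1 .
\end{equation}
From $2E=3G+Nb'-xG'$ we obtain
\begin{equation}\label{E}
0<\frac32G+\frac23ND\Big(1+\frac{\tau t}3\Big)-\frac12D\chi\le E\le3Yb+ab' .
\end{equation}
Hence $\Sigma=Y(M-1)+E>0$, and $b$ is a multiplier. By \eqref{musig}, $\mu_1>0$, so $\beta_r\ge0$.

Put $p:=tD/\rho$. Lemma \ref{ball} gives $D/\rho\le3/(3+4s)$ and $t\le s/2$. It also gives $t^2\le\frac38s$, because $\log(1+h)\le\sqrt h$. Therefore
\begin{equation}\label{p}
p\le\frac{3\bar t(s)}{3+4s}\le\frac38,\qquad tp\le\frac9{32},\qquad \frac{ab'}Y=\frac43p+\frac49\tau tp\le\frac43p+\frac\tau8 .
\end{equation}
By \eqref{basic}, \eqref{E} and \eqref{p}, $E/Y\le\frac8{25}+\frac12+\frac18<1$. Thus $H>0$.

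We turn to the sign of $\alpha'$. By \eqref{musig}, $(\log(\beta/r))'=-(xK+G)/M$. Differentiating $\theta/r=Y-H/M$ as well, we find
\begin{equation}\label{I}
\frac{\alpha'}\alpha=\frac I{M\Sigma},\qquad I:=M\big(K(W-2)-YG-E'\big)+2H(xK+G+H).
\end{equation}
Next, $2E'=5G'+Nb''-xG''$, which means
\[
\frac32E'=xD''+D'\Big(N\Big(1+\frac{\tau t}3\Big)-5-\frac{\tau ax}3\Big)+\frac{\tau a}3D(ND+5).
\]
The coefficient of $D'$ is at least $\frac53a$, and $xD''\le-aD'$. Hence
\begin{equation}\label{Ep}
E'\le\frac49a\Big(D'+\tau D\Big(aD+\frac52\Big)\Big).
\end{equation}

\begin{lemma}\label{mono}
For the multiplier \eqref{b} we have $I\ge0$. Hence $\alpha_r\le0$, and Lemma \ref{FK} applies.
\end{lemma}

\noindent{\bf Proof} \emph{Case 1: $s\le2$.} Let $\tilde D:=\frac16+\frac13e^{-s}$. Then $\tau(a\tilde D+\frac52)\le a\tilde D$. Moreover $\tilde D^2\le\frac13e^{-s}$, since $e^{-s}\ge e^{-2}>1-\frac12\sqrt3$. By \eqref{Ep} and Lemma \ref{ball}(c), $E'\le0$. So $W''=2E'-G'\le0$ in this range, and $W'\le W/\sigma$.

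We drop $E'$ in \eqref{I} and get $I\ge KA_1+A_2$. Using \eqref{defs} and \eqref{W},
\begin{align*}
A_1&:=M(W-2)+2xH=x(YW-W')+W^2-2W-Nb\\
&\ \ge W(xY_1-4)\ge0,\\
A_2&:=2H(H+G)-MYG\\
&\ =Y^2(W-Nb)-2YW'-WYG+G\big(Y-\tfrac12G\big)+\tfrac12W'^2\\
&\ \ge-WY\Big(Y+\frac2\sigma+G\Big).
\end{align*}
Here $y=Y_1/a\in[\frac9{11},1]$, $xY_1=(a-2s)y\ge21y$ and $\sigma Y\le1+2y$. Since $t\le1$, we also have $\sigma G\le\frac2{25}\cdot\frac{28}9<\frac14$. With $K\ge\sigma^{-2}$ we conclude that
\[
\frac{\sigma^2I}W\ge21y-4-(1+2y)\Big(\frac{13}4+2y\Big)=\frac{25}2y-4y^2-\frac{29}4 .
\]
The last expression increases on $[\frac9{11},1]$ and exceeds $\frac14$ at $y=\frac9{11}$.

\medskip
\emph{Case 2: $s\ge2$.} Differentiating \eqref{ric} gives $K(N-2xY)-2Y^2=xK'-5K$. With $-K'\le2K/\sigma$ it follows that
\begin{align*}
K(W-2)-YG&=b(xK'-5K)-b'(xK+Y)\\
&\ge-K\Big(\frac{2b}\sigma+b+b'\Big)-b'(Y-2\sigma K).
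\end{align*}
In \eqref{Ep} we use $D'\le0$ and $D\le2Kv^2$. Altogether,
\begin{equation}\label{I2}
I\ge K(2xH-M\ell)+2H(H+G)-Mb'(Y-2\sigma K),
\end{equation}
where
\[
\ell:=\frac{2b}\sigma+b+b'+\frac49\tau t^2\Big(2D+\frac5a\Big).
\]

We first show that $\ell\le2H/Y$. By \eqref{E}, \eqref{p} and $tD\le p$,
\begin{align*}
\ell+\frac{2E}Y&\le\frac83(m+p)+\frac43D+\frac49\tau t(m+D+4p)+(1-\tau)\frac{28}{75}t+\tau(1-\tau)\frac{34}{225}t^2\\
&\le\frac83(m+p)+\frac43D+t\max\Big\{\frac49(m+D+4p),\frac{28}{75}\Big\}+\frac{17}{450}t^2=:\Xi .
\end{align*}
The expression $\Xi$ is increasing in each of $t,m,D,p$. The upper bounds
\[
m\le\frac{\bar t(s)}s,\qquad D\le\frac3{6+4s},\qquad p\le\frac{3\bar t(s)}{3+4s}
\]
decrease for $s\ge2$. For the last one, note that $(3+4s)\,d\bar t/ds-4\bar t$ is decreasing, and negative at $s=2$. On each interval below we evaluate these bounds at the left endpoint, and the bound $t\le\min\{2,\bar t(s)\}$ at the right endpoint. All entries are rounded up.
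\[
\begin{array}{c|ccccc}
s&[2,2.3]&[2.3,3]&[3,4]&[4,6]&[6,\infty)\\\hline
t&0.6972&0.8240&0.9745&1.2071&2\\
m&0.3178&0.3032&0.2747&0.2437&0.2012\\
D&0.2143&0.1974&0.1667&0.1364&0.1\\
p&0.1734&0.1715&0.1648&0.1539&0.1342\\\hline
\Xi&1.994&1.990&1.907&1.832&1.926
\end{array}
\]
Thus $\Xi<2$, and $\ell\le2H/Y$.

Next, the tangent to the logarithm at $4$ gives $\frac83t-1\le0.28+\frac s3$. Since $G\ge2$ and $t^2\le\frac38s$,
\[
W-1\le Nb-1+4\sigma\le\frac83t-1+\frac49\tau t^2+\frac4{25}(1-\tau)s\le\frac{3+4s}8 .
\]
In particular $M\le Y$, because $2\sigma Y\ge2+s$. Moreover $K\le Y^2D/\rho\le3Y^2/(3+4s)$. Therefore
\[
K(2xH-M\ell)=Kx(2H-Y\ell)-K(W-1)\ell\ge-\frac34HY .
\]
Further, $Y-2\sigma K\le Y-2/\sigma\le Y\frac{s-1}{s+1}$. Since $4s^2-23s+39>0$ and $t\le2$,
\[
b'\,\frac{s-1}{s+1}\le\frac{20}9\cdot\frac{3(s-1)}{(6+4s)(s+1)}\le\frac{20}{99}.
\]
Finally $p\le0.174$, so \eqref{basic}, \eqref{E} and \eqref{p} give
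\[
\frac HY\ge1-3b-\frac{ab'}Y\ge0.448,\qquad \frac{H+G}Y\ge1-b-\frac{ab'}Y\ge0.607 .
\]
We insert these estimates into \eqref{I2} and obtain
\[
\frac I{Y^2}\ge2\cdot0.448\,\Big(0.607-\frac38\Big)-\frac{20}{99}>0 .
\]
This completes the proof. \hfill$\square$

\section{Positivity of the remainder}

We keep the multiplier \eqref{b}, and we set
\[
\omega:=\frac v{v+xD}\in(0,1],\qquad V:=(1-b)(1+Nb).
\]
Since $x\omega D=(1-\omega)v$, the coefficient $\tilde b$ of Lemma \ref{id} is
\[
\tilde b=b-\frac12x\omega b'=\frac23v\Big(1+\omega\Big(1+\frac{\tau t}3\Big)\Big)\in(0,b].
\]
Our aim is the inequality
\begin{equation}\label{key}
\Sigma-xC^2-\frac{N\tilde b^2}V\,xC^2\ge\frac3a .
\end{equation}

We begin by replacing $C$ with a simpler quantity. As $M,H>0$, we have $C>0$. Let $F:=\frac12G-\frac23N\omega D$. We use $2vE\ge3vG+Nvb'-xD(G-2)$, which follows from \eqref{basic}, and the identity $vb'-2bD+\frac43vD=0$. They give
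\begin{align*}
2(v+xD)(Y-F-C)&=2vE-2(W-1)D-(v+xD)G+\tfrac43NvD\\
&\ge2vG-4\sigma D\ge0 .
\end{align*}
Thus $0<C\le Y-F$. Since $t\le2\rho\le\frac34G$ and $1/D\ge\frac43s$,
\[
\frac1{\omega D}=\frac1D+\frac xv\ge\frac43a\sigma+\frac{4ax}{3G}\ge\frac{4a}{3G}.
\]
Hence $|F|\le\frac12G$. Also $\sigma Y\ge1+\frac s2\ge\frac12G$, so that
\begin{equation}\label{CY}
\sqrt x\,C\le(1-\sigma)\big(Y+\tfrac12G\big)\le Y .
\end{equation}

Now $\Sigma=xY^2+Y(Nb-xG)+E$, and therefore
\[
\Sigma-xC^2\ge\Sigma-x(Y-F)^2=\frac43N\rho\Big(\omega+\frac{\tau t}6\Big)+E-xF^2 .
\]
We insert \eqref{E}, the bound for $\chi$ in \eqref{basic}, and $\frac32G-\frac14G^2\ge2$. This yields
\begin{equation}\label{gain}
\frac{\Sigma-xC^2}N\ge\frac29\tau t+\frac43\rho\omega+D\Big(\frac13+\frac{41}{18a}\Big)+\frac2N .
\end{equation}

It remains to estimate the last term on the left of \eqref{key}. The expression $V$ is increasing in $b\in[0,\frac8{75}]$, and $b\ge\frac{4t}{3a}$. Hence $V\ge1+\frac43t\,(\frac{46}{25}-\frac8{75}t)$. This bound increases with $t\in[0,2]$, and $t\ge\frac32\delta$. So
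\[
V\ge1+2t\qquad\text{and}\qquad V\ge1+\tfrac72\delta .
\]
By convexity in $\omega$,
\[
Y^2\tilde b^2\le\frac49\rho^2+\frac43\rho^2\omega\Big(1+\frac t3\Big)\Big(1+\frac t9\Big).
\]
The inequality $\frac49\rho^2\le(\frac16-\frac D9)(1+\frac72\delta)$ is equivalent to $4D^2\le1$, so it holds. Furthermore,
\[
\rho\Big(1+\frac t3\Big)\Big(1+\frac t9\Big)\le\min\Big\{1,\frac12+\frac23t\Big\}\Big(1+\frac{13}{24}t\Big)\le\frac9{16}(1+2t).
\]
The middle term is convex on $[0,\frac34]$ and on $[\frac34,2]$, so the last step need only be checked at $t=0,\frac34,2$. With \eqref{CY} we arrive at
\begin{equation}\label{loss}
\frac{\tilde b^2}V\,xC^2\le\frac16-\frac D9+\frac34\rho\omega .
\end{equation}

We subtract \eqref{loss} from \eqref{gain}. From $t\ge\frac32\delta$ and $a\ge25$ we get
\[
\frac29\tau t\ge\frac\delta3-\frac{25\delta}{3a},\qquad
\omega\ge\frac v{v+D}\ge\frac{3\delta}{2a(D+0.03)},\qquad
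\frac19+\frac{41}{18a}\ge\frac5a .
\]
Since $\frac13\delta+\frac13D=\frac16$, the difference is at least
\[
\frac1a\Big(\frac78\,\frac{\rho\delta}{D+0.03}+5D+1-\frac{25}3\delta\Big)+\frac2N-\frac1a .
\]
The bracket, multiplied by $D+0.03$, equals $\frac{341}{24}D^2-\frac{979}{240}D+\frac{137}{400}$. This polynomial has negative discriminant and is therefore positive. As $2-N/a=3/a$, inequality \eqref{key} follows.

Let $V_1:=1+(N-1)b$. Then $V\le V_1-N\tilde b^2$, and \eqref{key} implies
\[
L\le\Big(1-\frac{N\tilde b^2}{V_1}\Big)\Big(1-\frac3{a\Sigma}\Big),\qquad\text{so that}\qquad
1-L-\frac{N\tilde b^2}{V_1}\ge\frac{3V}{aV_1\Sigma}.
\]
Since $\sigma^2\Sigma$ is bounded, the right hand side is at least a positive multiple of $\sigma^2$. The first three terms in Lemma \ref{id} equal
\[
\frac{V_1}N\Big(\eta+\frac{N\tilde b}{V_1}\xi\Big)^2+\Big(1-L-\frac{N\tilde b^2}{V_1}\Big)\xi^2,
\]
where $\tilde b=O(\sigma)$. The coefficients of $|Z|^2$ and $|T|^2$ exceed $\frac12$, because $L<1$ and $\tilde b\le b\le\frac8{75}$. We record the result.

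\begin{lemma}\label{pos}
For the multiplier \eqref{b} there is a constant $k>0$, depending only on $n$, such that $Q_b\ge k\,\mathcal D$ wherever $u\ne0$ and $\nabla u\ne0$.
\end{lemma}

\section{The ball is the only minimizer}

Let $n\ge48$, $|\Omega|=|B|$ and $u\in C_c^\infty(\Omega)$. Let $w$ and $w_0$ be the functions of Section 4 which belong to the multipliers $b$ from \eqref{b} and $b_0$ from Remark \ref{dir}. By Lemma \ref{pos} and \eqref{upper}, there is $\varepsilon=\varepsilon(n)>0$ such that
\[
Q_b+\varepsilon Q_{b_0}\ge0
\]
for all values of $(u,\nabla u,\nabla^2u)$ with $u\ne0$ and $\nabla u\ne0$. By continuity the condition $\nabla u\neq0$ may be omitted. On $\{u=0\}$ both terms vanish almost everywhere. So the inequality holds almost everywhere in $\R$, and we integrate it. The divergence terms in \eqref{Q} drop out, and $\int|\nabla^2u|^2=\int|\Delta u|^2$. Hence
\[
(1+\varepsilon)\int\big(|\Delta u|^2-\Lambda_0|\nabla u|^2\big)\ge\int\big(\alpha|\nabla w|^2-\lambda w^2\big)+\varepsilon\int\big(|\nabla w_0|^2-\lambda_1(B)w_0^2\big).
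\]
The support of $u$ has measure less than $|\Omega|$, and $r=1$ only on the null set $\{u=0,\ \nabla u\ne0\}$. By \eqref{gr} and Lemmas \ref{FK} and \ref{mono}, the first integral on the right is nonnegative.

Since $w_0\in H^1_0(\Omega)$, the second integral is at least $(\lambda_1(\Omega)-\lambda_1(B))\int w_0^2$. The first factor is nonnegative by the Faber--Krahn inequality. Moreover $w_0\ge k_0|\nabla u|$ with $k_0:=\inf\psi_0/P>0$. By density of $C_c^\infty(\Omega)$ in $H^2_0(\Omega)$, we obtain \eqref{main} with $c_n=\varepsilon k_0^2/(1+\varepsilon)$.

\medskip
Now let $n\ge2$ be arbitrary. For $n\le47$, inequality \eqref{main} follows from \eqref{dsz} with $c_n=\Lambda(B)/\lambda_1(B)$. Denote by
\[
\mathcal A(\Omega):=\min\Big\{\frac{|\Omega\triangle B'|}{|B|}:\ B'\text{ is a translate of }B\Big\}
\]
the Fraenkel asymmetry. Brasco, De Philippis and Velichkov \cite{BDV} proved that, for open sets with $|\Omega|=|B|$, the difference $\lambda_1(\Omega)-\lambda_1(B)$ is at least a positive dimensional constant times $\mathcal A(\Omega)^2$. As in \cite{Su} for the vibrating plate, this estimate carries over to $\Lambda$.

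Suppose finally that $\Lambda(\Omega)=\Lambda(B)$. Then $\mathcal A(\Omega)=0$. Since $\Omega$ is open, $\Omega\subset B$ after a translation. A minimizer in $H^2_0(\Omega)$ exists and is also a minimizer in $H_0^2(B)$. Hence $U\in H^2_0(\Omega)$. Every $\varphi\in C_c^\infty(B)$ is the product of $U$ and the smooth function $\varphi/U$, so $H^2_0(\Omega)=H^2_0(B)$. Conversely, this identity clearly implies $\Lambda(\Omega)=\Lambda(B)$. We have reached our main result.

\begin{theorem}\label{thm}
Let $n\ge2$. There are constants $c_n,c_n'>0$ such that every open set $\Omega\subset\R$ with $|\Omega|=|B|$ satisfies
\[
\Lambda(\Omega)-\Lambda(B)\ge c_n\big(\lambda_1(\Omega)-\lambda_1(B)\big)\ge c_n'\,\mathcal A(\Omega)^2 .
\]
In particular $\Lambda(\Omega)\ge\Lambda(B)$. Equality holds here if and only if, after a translation, $\Omega\subset B$ and $H^2_0(\Omega)=H^2_0(B)$. If $\Omega$ is the interior of its closure, for instance a Lipschitz domain, then equality holds only for a ball.
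\end{theorem}

\begin{remark}\upshape
The exponent $2$ cannot be lowered. Let $S_h=\operatorname{diag}(e^h,e^{-h},1,\dots,1)$. The buckling quotient of $U\circ S_h^{-1}$ is a smooth even function of $h$, so $\Lambda(S_hB)-\Lambda(B)=O(h^2)$. On the other hand, $\mathcal A(S_hB)$ is of order $|h|$. We do not determine the best constant $c_n$, and we do not decide whether \eqref{dsz} itself holds for $n\ge48$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AB} M. S. Ashbaugh and D. Bucur, On the isoperimetric inequality for the buckling of a clamped plate, \emph{Z. Angew. Math. Phys.} 54 (2003), 756--770.
\bibitem{AL} M. S. Ashbaugh and R. S. Laugesen, Fundamental tones and buckling loads of clamped plates, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 23 (1996), 383--402.
\bibitem{BDV} L. Brasco, G. De Philippis and B. Velichkov, Faber--Krahn inequalities in sharp quantitative form, \emph{Duke Math. J.} 164 (2015), 1777--1831.
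\bibitem{DSZ} G. Dai, Y. Sun and Y. Zhang, Proof of the P\'olya--Szeg\H{o} conjecture up to dimension 47, arXiv:2611.15243 (2026).
\bibitem{KW} K. Knappmann and A. Wagner, Optimality conditions for the buckling of a clamped plate, arXiv:1408.6982 (2014).
\bibitem{PS} G. P\'olya and G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.
\bibitem{St} K. Stollenwerk, On the optimal domain for minimizing the buckling load of a clamped plate, arXiv:2110.02545 (2021).
\bibitem{Su} D. Suragan, Rayleigh's conjecture in dimensions four and five, arXiv:2611.11250 (2026).
\bibitem{Sz} G. Szeg\H{o}, On membranes and plates, \emph{Proc. Nat. Acad. Sci. U.S.A.} 36 (1950), 210--216.
\bibitem{TZ} Tang and Zhang, Proof of the planar P\'olya--Szeg\H{o} buckling conjecture, unpublished preprint (2026), cited here as described in \cite{DSZ,Su}.
\end{thebibliography}

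\end{document}
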